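\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath}
\usepackage{a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\norm}[1]{\Vert #1\Vert}

\begin{document}
\title[Failure of the Weyl law for resonances]{Failure of the Weyl law for
resonances of smooth compactly supported potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In every odd dimension $d\ge3$ we find smooth, nonnegative, compactly
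supported potentials for which the number $N(R)$ of resonances in the disk of
radius $R$ has no Weyl asymptotics: $N(R)/R^d$ does not converge as
$R\to\infty$. This is the generic behaviour among potentials supported in two
thin parallel plates.
\end{abstract}

\maketitle

\section{Introduction}

Let $V$ be a bounded, compactly supported potential on $\bbR^d$, with $d$ odd.
The resolvent
\[
R_V(\la):=(-\Delta+V-\la^2)^{-1}
\]
is bounded on $L^2$ when $\im\la$ is large, and it continues meromorphically to
$\bbC$ as a map $L^2_{\rm comp}\to L^2_{\rm loc}$, see \cite[Ch.~3]{DZ}. Its
poles are the \emph{resonances} of $V$. A resonance $\la_0\ne0$ has multiplicity
\[
m(\la_0):=\rank\oint_{\la_0}R_V(\la)\,2\la\,d\la ,
\]
and we write $N_V(R)$ for the number of resonances with $0<|\la|\le R$, counted
with multiplicity.

The function $N_V$ is the counterpart in scattering theory of the eigenvalue
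counting function of a bounded domain. Zworski \cite{Z3} proved that
$N_V(R)=O(R^d)$, and a basic question is whether there is always a Weyl law,
\begin{equation}\label{weyl}
N_V(R)=c_VR^d+o(R^d).
\end{equation}
For $d=1$ the answer is yes, by a theorem of Zworski \cite{Z1}; see also Froese
\cite{Fr}. For $d\ge3$, Zworski \cite{Z2} proved \eqref{weyl} for radial
potentials which are $C^2$ on a closed ball and jump at its boundary. Stefanov
\cite{St} showed that these potentials are extremal among all those supported in
the ball. Christiansen \cite{Ch1} introduced plurisubharmonic functions into the
subject, and Christiansen--Hislop \cite{CH} proved that $N_V$ has order of growth
$d$ for generic $V$. Following further work of Christiansen \cite{Ch3}, Dinh--Vu
\cite{DV} considered holomorphic families of potentials supported in a ball which
contain one of Zworski's radial examples, and obtained \eqref{weyl} outside a
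pluripolar set of parameters. Cunningham \cite{Cu} recently showed that generic
potentials attain the optimal upper bound for the integrated counting function,
in even dimensions as well. In the semiclassical setting, Sj\"ostrand \cite{Sj}
proved a Weyl law for randomly perturbed potentials.

For a general potential in dimension $d\ge3$ the existence of asymptotics has
remained open; the surveys \cite{Z4,DZ} describe the problem. To our knowledge no
counterexample to \eqref{weyl} was known, even among complex potentials. (The
complex potentials without resonances found by Christiansen \cite{Ch2} satisfy
\eqref{weyl} with $c_V=0$.)

\bigbreak
We show that \eqref{weyl} is false in general. Write
$x=(x',x_d)\in\bbR^{d-1}\times\bbR$, and for small $\eta>0$ consider the pair of
parallel plates
\[
K_\eta:=\bigl\{x;\ |x'|\le1,\ \bigl||x_d|-\tfrac12\bigr|\le\eta\bigr\}.
\]
Let $\cX$ be either the space of real smooth functions on $\bbR^d$ supported in
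$K_\eta$, or the cone of nonnegative functions in that space. In both cases $\cX$
is a complete metric space in the $C^\infty$ topology.

\begin{theorem}\label{main}
Let $d\ge3$ be odd and let $\eta>0$ be sufficiently small. There exist
$\gamma>0$ and a dense $G_\delta$ subset of $\cX$ on which
\[
\limsup_{R\to\infty}\frac{N_V(R)}{R^d}\ \ge\
\liminf_{R\to\infty}\frac{N_V(R)}{R^d}+\gamma .
\]
In particular, there are nonnegative potentials $V\in C_0^\infty(\bbR^d)$ which
do not satisfy \eqref{weyl} for any constant $c_V$.
\end{theorem}

Replacing $V(x)$ by $s^2V(s(x-x_0))$ multiplies the resonances by $s$, and every
compact set fits inside $K_\eta$ after a dilation and a translation. Hence every
real potential in $C_0^\infty(\bbR^d)$ is a limit, in $C^\infty$ and with
supports in a fixed compact set, of potentials without a Weyl law. The theorem
does not decide the conjectured lower bound $N_V(R)\ge cR^d$ for real $V\ne0$.
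Our argument also uses the gap between the plates, and gives no information about
the generic potential on a convex set.

The proof has two points in common with the work of Borthwick--Guillarmou \cite{BG} on
hyperbolic manifolds with cusps, which builds on \cite{GZ,CV}. There, resonances
of size $R$ are counted by a determinant adapted to the scale $R$. Once the error
terms are carried by a hypersurface, only $O(R^{d-1})$ singular values matter.
Those authors also observe that a model space may have few resonances and yet a
very large resolvent, and they suggest that a compact perturbation might turn
this size into resonances. Both points have counterparts in Euclidean space, where the
reduction to a hypersurface goes back to \cite{Z3}.

Our models are the potentials which are analytic along the plates. These reflect
waves like flat mirrors, so that almost every ray escapes, and they have few
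resonances near the real axis. On the other hand, the free resolvent between the
two plates has about $R^{d-1}$ large singular values just below the real axis. We
convert these into $cR^d$ resonances by an array of small scatterers adapted to
the scale $R$. Because so few singular values matter, the growth bound for the
determinant survives multiplication of the potential by a small power of $R$.
This allows us to give the model the extra resonances of the array by an
arbitrarily small perturbation. Approximating the result by a new model removes
them again at much larger scales, and Baire's theorem makes the two behaviours
alternate.

Several ingredients are borrowed. The upper bound near the real axis follows
the method of Sj\"ostrand--Zworski \cite{SZ}, with a distortion of the kind
introduced by Hunziker \cite{Hu}. The use of subharmonicity with respect to the
potential is due to Christiansen \cite{Ch1}. The contrast between analytic
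non-selfadjoint operators and their rough perturbations is familiar from
Hager--Sj\"ostrand \cite{HaS}. Irregular growth of Fourier--Laplace transforms in
several variables, a linear relative of our theorem, was studied by
H\"ormander--Sigurdsson \cite{HoS}.

Near the real axis the oscillation is much stronger. For a suitable $\theta>0$
and generic $V\in\cX$, the number of resonances in the rectangle
$[2R,4R]+i[-\theta R,0]$, divided by $R^d$, has lower limit $O(\eta^{1/5})$,
while its upper limit is bounded below independently of $\eta$ (see
Proposition~\ref{sector.prop}).

We fix notation and introduce the determinant in \S\ref{setup.sec}. The analytic
models are treated in \S\ref{an.sec} and the arrays in \S\ref{arr.sec}. The two
estimates are combined in \S\ref{global.sec}, where Theorem~\ref{main} is proved.
The Appendix contains a matrix estimate needed for the arrays.

\section{Geometry and setup}\label{setup.sec}

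\subsection{Notation and parameters}
All potentials are supported in the ball $B:=\{|x|<2\}$. The scatterers will be
placed on the two disks
\[
\Pi_\pm:=\{|x'|\le\rho,\ x_d=\pm\tfrac12\},\qquad\rho:=\tfrac1{100}.
\]
The frequency scale $R$ is a large parameter, and $z=\la/R$ is the rescaled
spectral variable. In the $z$-plane we use the sets
\[
\cA:=\{\tfrac12<|z|<6\},\qquad\Omega:=\{1<|z|<5\},\qquad
\Sigma:=[2,4]+i[-\theta,0],\quad\theta:=\tfrac1{16}\eta^{6/5}.
\]
Integrals over subsets of $\bbC$ are taken with respect to area unless another
measure is shown. The letters $C,c$ stand for positive constants depending only
on $d$; any further dependence is shown by a subscript. The trace norm is
$\norm{\cdot}_1$, and $\mu_j$ is the $j$-th singular value.

We call $V\in\cX$ \emph{tangentially analytic} if it agrees on
$\{|x'|\le1-\eta\}$ with a smooth function $\widetilde V$ on
$\bbC^{d-1}\times\bbR$ which is entire in $x'$. Let $\cX_0$ be the set of
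tangentially analytic elements of $\cX$. When $\cX$ is the nonnegative cone, we
also require the elements of $\cX_0$ to be strictly positive on $\Pi_\pm$.

\begin{lemma}\label{dense.lemma}
The set $\cX_0$ is dense in $\cX$.
\end{lemma}

\begin{proof}
Take $\chi\in C_0^\infty(\{|x'|<1\};[0,1])$ equal to $1$ for $|x'|\le1-\eta$. Take
a smooth $\chi_1(x_d)\ge0$, supported in $\{||x_d|-\frac12|\le\eta\}$ and
positive at $\pm\frac12$. For $V\in\cX$ and $s>0$, the function
\[
\chi\,e^{s\Delta_{x'}}V+(1-\chi)V+s\chi\chi_1
\]
belongs to $\cX_0$, and it tends to $V$ in $C^\infty$ as $s\to0$.
\end{proof}

\subsection{The scattering determinant}
We recall three facts about the free resolvent from \cite[\S3.1]{DZ}. Its kernel is
\begin{equation}\label{kernel}
R_0(\la;x,y)=e^{i\la|x-y|}|x-y|^{2-d}\,\pi_d(\la|x-y|),
\end{equation}
where $\pi_d$ is a polynomial of degree $(d-3)/2$. As an operator on $L^2(B)$,
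\begin{equation}\label{R0.bound}
\norm{R_0(\la)}\le C/|\la|,\qquad\im\la\ge-2,\quad|\la|\ge1 .
\end{equation}
Finally, let $E(\la):L^2(S^{d-1})\to L^2(B)$ have kernel $e^{i\la x\cdot\omega}$,
and let $E(\la)^t$ be its transpose. Then
\begin{equation}\label{stone}
R_0(\la)-R_0(-\la)=a_d\la^{d-2}E(\la)E(-\la)^t,\qquad a_d:=\tfrac i2(2\pi)^{1-d}.
\end{equation}

For a complex potential $V$, and for $\im\la\le2$ and
$|\la|\ge C(1+\norm V_\infty)$, set
\[
A_V(\la):=a_d\la^{d-2}E(-\la)^t\bigl(I+VR_0(-\la)\bigr)^{-1}VE(\la),\qquad
D_V(\la):=\det(I+A_V(\la)).
\]
By \eqref{R0.bound} the inverse exists and has norm at most $2$, and $D_V(\la)$ is
holomorphic in $\la$ and $V$. For real $V$, $D_V(\la)$ is the determinant of the
scattering matrix at $-\la$. Its zeros in this region are then exactly the
resonances with $|\la|\ge C(1+\norm V_\infty)$, with their multiplicities
\cite[\S3.7]{DZ}.

Fix $\zeta\in C^\infty(\bbR;[0,1])$ equal to $1$ on $(-\infty,0]$ and to $0$ on
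$[1,\infty)$. For large $R$ and $\norm V_\infty\le R^{1/2}$, define
\[
u_{V,R}(z):=R^{-d}\zeta(R\im z)\log|D_V(Rz)|,\qquad z\in\cA,
\]
with the value $0$ when $\im z\ge1/R$. Let $\nu_{V,R}$ be $R^{-d}$ times the
counting measure of the zeros of $z\mapsto D_V(Rz)$ in $\cA\cap\{\im z<2/R\}$.

\begin{lemma}\label{growth.lemma}
For large $R$ and all complex $V$ with $\norm V_\infty\le R^{1/2}$, we have
$u_{V,R}\le C$ on $\cA$. The measure $\nu_{V,R}$ is carried by $\{\im z<0\}$, and
\begin{equation}\label{riesz}
\Delta u_{V,R}=2\pi\nu_{V,R}+e_{V,R},\qquad
|e_{V,R}|\le CR^{1/2}\,\mathbf 1_{\{0\le\im z\le1/R\}} .
\end{equation}
Every sequence of such functions $u_{V,R}$ with $R\to\infty$ has a subsequence
converging in $L^1(\Omega)$. In particular, $\norm{u_{V,R}}_{L^1(\Omega)}\le C$
for large $R$.
\end{lemma}

\begin{proof}
Let $R/4\le|\la|\le7R$. Replace $e^{i\la x\cdot\omega}$ by its Taylor polynomial
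of degree $N$. For $N\ge CR$ the error is at most $e^{-N}$. The resulting operator
has rank $O(N^{d-1})$, since $\omega$ ranges over a sphere. Therefore
\[
\mu_j(A_V(\la))\le\exp\bigl(CR-cj^{1/(d-1)}\bigr),
\]
and Weyl's inequality gives $\log|D_V(\la)|\le\sum_j\log(1+\mu_j)\le CR^d$.

By \eqref{stone}, $D_V(\la)$ is also the determinant of
\[
I+\bigl(I+VR_0(-\la)\bigr)^{-1}V\bigl(R_0(\la)-R_0(-\la)\bigr).
\]
For $|\im\la|\le2$ the second term has norm $O(R^{-1/2})$ by \eqref{R0.bound}. Its
trace norm is $O(R^{d-3/2})$, because $E(\pm\la)$ have bounded Hilbert--Schmidt
norms. So $D_V$ has no zeros in this strip, and $\log|D_V|=O(R^{d-3/2})$ there.
Being harmonic, $\log|D_V|$ has a gradient of the same size for $|\im\la|\le1$.
This proves \eqref{riesz}.

The logarithmic potential of $e_{V,R}$ is $O(R^{-1/2})$ uniformly on $\cA$. After
subtracting it we have subharmonic functions on $\cA$ which are uniformly bounded
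above and tend to $0$ on $\cA\cap\{\im z>0\}$. Such a sequence is relatively
compact in $L^1_{\rm loc}(\cA)$ \cite[Thm.~4.1.9]{Ho}.
\end{proof}

For fixed $R$, the map $V\mapsto u_{V,R}$ is continuous from $L^\infty$ to
$L^1(\Omega)$, since $D_V$ depends continuously on $V$ and is not identically
zero. We measure the number of resonances by the functional
\[
J_R(V):=\int_\Omega u_{V,R}.
\]

\begin{lemma}\label{jensen.lemma}
There is $c_d>0$ such that, for each real $V$,
\[
c_d\liminf_{R\to\infty}\frac{N_V(R)}{R^d}\le\liminf_{R\to\infty}J_R(V)
\le\limsup_{R\to\infty}J_R(V)\le c_d\limsup_{R\to\infty}\frac{N_V(R)}{R^d}.
\]
\end{lemma}

\begin{proof}
For large $r$, let $U(r)$ be the mean of $\zeta(\im\la)\log|D_V(\la)|$ on
$|\la|=r$. Green's formula and \eqref{riesz} give
$rU'(r)=N_V(r)+O_V(r^{d-1/2})$. Since
$J_R(V)=2\pi R^{-d-2}\int_R^{5R}U(r)\,r\,dr$, the claim follows with
$c_d=2\pi(5^{d+2}-1)/(d(d+2))$.
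\end{proof}

\section{Resonances for tangentially analytic potentials}\label{an.sec}

Throughout this section $V$ is tangentially analytic. We scale the variable $x'$
into the complex domain everywhere except near the rims of the plates. The rims
have codimension two, which makes the cost of this exception small.

\subsection{Complex distortion}
Choose a smooth convex function $g$ on $[0,\infty)$ with $g=0$ on $[0,2]$ and
$g'(r)=r$ for $r\ge5$, and put $f(x):=\frac12|x'|^2+g(|x|)$. The Hessian $f''$ is
bounded, and
\begin{equation}\label{hess}
\langle f''(x)\xi,\xi\rangle\ge|\xi'|^2\quad\text{for all }x,\qquad
\langle f''(x)\xi,\xi\rangle=2|\xi'|^2+\xi_d^2\quad\text{for }|x|\ge5 .
\end{equation}
Let $b\in C^\infty(\bbR^d;[0,1])$ vanish within distance $2\eta$ of the set
$\{|x'|=1,\ |x_d|=\frac12\}$ and equal $1$ at distance at least $3\eta$, with
$|\nabla b|\le C/\eta$. Write $Z$ for the closed $3\eta$-neighbourhood of this set.
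Its volume is at most $C\eta^2$. The vector field $F:=b\nabla f$ satisfies
$\norm{F'}_\infty\le C/\eta$, and $F=(bx',0)$ on $B$.

Set $\tau:=c_1\eta$, with $c_1>0$ small and depending only on $d$. For real $t$
with $|t|<2\tau$, the map $\Phi_t(x):=x+tF(x)$ is a diffeomorphism, and
$U_tv:=(\det\Phi_t')^{1/2}\,v\circ\Phi_t$ is unitary. We have
\begin{equation}\label{Vt}
V(\Phi_t(x))=
\begin{cases}
\widetilde V(x'+tb(x)x',x_d),&|x'|\le1-\eta,\\
V(x),&|x'|>1-\eta .
\end{cases}
\end{equation}
Indeed, both sides vanish unless $x\in B$ and $||x_d|-\frac12|\le\eta$. At such a
point either $b(x)=0$ or $||x'|-1|\ge\sqrt3\,\eta$. In the second case $x$ and
$\Phi_t(x)$ lie on the same side of $\{1-\eta\le|x'|\le1\}$.

It follows that $P_t:=U_t(-\Delta+V)U_t^{-1}$ extends to a holomorphic family of
differential operators $H^2\to L^2$ for complex $|t|<2\tau$. The principal symbol
of $P_t$ does not involve $V$. It is
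\begin{equation}\label{symbol}
p_t(x,\xi)=\bigl((I+tF'(x)^T)^{-1}\xi\bigr)^2,\qquad
\bigl|p_t-|\xi|^2\bigr|\le Cc_1|\xi|^2,
\end{equation}
where $v^2=\sum_jv_j^2$.

\begin{lemma}\label{dist.lemma}
Let $\la_0\ne0$ be a resonance of $V$ with $-\arctan\tau<\arg\la_0\le0$. Then
$\la_0^2$ is an isolated eigenvalue of $P_{i\tau}$ of algebraic multiplicity at
least $m(\la_0)$.
\end{lemma}

\begin{proof}
Let $\chi$ be the characteristic function of a ball on which $b=0$. By
\eqref{symbol} and G\aa rding's inequality, $P_t+s^2$ is invertible for all
$|t|<2\tau$ when $s>0$ is large. The identity
\begin{equation}\label{same}
\chi R_V(\la)\chi=\chi(P_t-\la^2)^{-1}\chi,\qquad\la=is,
\end{equation}
holds for real $t$, because $U_t$ is the identity on that ball. By analyticity it
holds for $t=i\tau$.

The elliptic operator $P_{i\tau}$ has constant coefficients for $|x|\ge5$, with
symbol $(1+2i\tau)^{-2}|\xi'|^2+(1+i\tau)^{-2}\xi_d^2$. The range of this symbol is
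the closed sector between the rays of argument $-2\arctan2\tau$ and
$-2\arctan\tau$. For $\la^2$ outside this sector $P_{i\tau}-\la^2$ is Fredholm, so
its inverse is meromorphic. Thus \eqref{same} extends to
$-\arctan\tau<\arg\la\le\pi/2$.

Let $\Pi:=\oint_{\la_0}R_V(\la)2\la\,d\la$. By \eqref{same}, it remains to show
that $\rank\chi\Pi\chi=\rank\Pi$. The range of $\Pi$ is annihilated by a power of
$-\Delta+V-\la_0^2$. By repeated unique continuation, multiplication by $\chi$ is
injective on it. The kernel of $\Pi$ is symmetric, so
$\rank\Pi\chi=\rank\chi\Pi=\rank\Pi$. Using the injectivity once more gives
$\rank\chi\Pi\chi=\rank\Pi\chi$.
\end{proof}

\subsection{Eigenvalue estimates}

\begin{prop}\label{upper.prop}
If $\eta$ is sufficiently small, then every tangentially analytic $V$ satisfies
\[
\limsup_{R\to\infty}\nu_{V,R}(\Sigma)\le C\eta^{1/5},
\]
with $C$ independent of $V$ and $\eta$.
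\end{prop}

\begin{proof}
Put $h:=1/R$, $Q:=h^2P_{i\tau}$, $p:=p_{i\tau}$ and $a:=\eta^{6/5}=16\theta$. Note
that $a/\tau\le C\eta^{1/5}$. By Lemma~\ref{dist.lemma} it suffices to count the
eigenvalues of $Q$ in $[3,16]+i[-a/2,0]$. Cover this rectangle by $O(a^{-1/2})$
boxes
\begin{equation}\label{box}
[E-\tfrac12\sqrt a,\,E+\tfrac12\sqrt a]+i[-\tfrac12a,0],\qquad E\in[3,16].
\end{equation}
The box \eqref{box} lies in the disk of radius $1+\frac34a$ about $z_0:=E+i$.

We first examine the set of $(x,\xi)$ where $|p-z_0|\le1+2a$. By \eqref{symbol} we
have $1\le|\xi|\le5$ on this set, and $|p-z_0|\ge\frac34$ everywhere if $c_1$ is
small. For $x\notin Z$ we have $F'=f''$, and diagonalizing $f''$ gives
\[
\im p\le-\tau\langle f''(x)\xi,\xi\rangle .
\]
So, by \eqref{hess}, at a point of this set with $x\notin Z$,
\[
|x|\le5,\qquad|\xi'|^2\le2a/\tau,\qquad|\re p-E|\le C\sqrt a,\qquad|p-z_0|\ge1 .
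\]
In particular the set is compact. Since $p$ is homogeneous in $\xi$, polar
coordinates show that its part with $x\notin Z$ has volume at most
$C\sqrt a\,(a/\tau)^{(d-1)/2}\le C\sqrt a\,\eta^{1/5}$. Its part with $x\in Z$ has
volume at most $C\eta^2$. Hence
\begin{equation}\label{volume}
\iint\log^+\frac{1+a}{|p-z_0|}\,dx\,d\xi\le Ca^{3/2}\eta^{1/5}+C\eta^2\le C\eta^2 .
\end{equation}

Let $s_1\le s_2\le\cdots$ be the square roots of the min-max values of
$S:=(Q-z_0)^*(Q-z_0)$. This is an elliptic selfadjoint semiclassical operator with
principal symbol $|p-z_0|^2$, so $s_1\ge\frac12$ for small $h$. We use the
semiclassical Weyl law \cite[Ch.~9]{DS} in the following form. If $\varphi$ is
continuous and vanishes on $[\alpha,\infty)$, with $\alpha$ below the lower limit
of the symbol at infinity, then
\[
\tr\varphi(S)=(2\pi h)^{-d}\Bigl(\iint\varphi(|p-z_0|^2)\,dx\,d\xi+o(1)\Bigr).
\]
With \eqref{volume} this gives $\sum_j\log^+((1+a)/s_j)\le C\eta^2h^{-d}$ for small $h$.

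If $z_1,\dots,z_n$ are the eigenvalues of $Q$ in \eqref{box}, repeated according to
algebraic multiplicity, then Weyl's inequality gives
$s_1\cdots s_n\le\prod_j|z_j-z_0|\le(1+\frac34a)^n$. Therefore
\[
can\le n\log\frac{1+a}{1+\frac34a}\le\sum_j\log^+\frac{1+a}{s_j}\le C\eta^2h^{-d}.
\]
Summing over the boxes, we find at most $Ca^{-3/2}\eta^2R^d=C\eta^{1/5}R^d$
eigenvalues.
\end{proof}

\section{Resonances for arrays of small scatterers}\label{arr.sec}

In this section $L$ is a large integer and
\begin{equation}\label{line}
\sigma:=L\log R,\qquad\la\in[2R,4R]-i\sigma .
\end{equation}
How large $R$ must be depends on $L$, but the exponents $C$ in bounds of the form
$R^C$ do not. By taking $L$ large we can therefore absorb such a factor in any
fixed positive power of $e^\sigma$.

\subsection{Construction of the arrays}
For a constant $\ell\ge1$, let
\[
X:=\{p\in\Pi_-;\ p'\in\ell R^{-1}\bbZ^{d-1}\},\qquad
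Y:=\{q\in\Pi_+;\ q'\in R^{-2}\bbZ^{d-1}\},\qquad m:=\#X .
\]
The next lemma is proved in the Appendix.

\begin{lemma}\label{matrix.lemma}
There is a choice of $\ell$, depending only on $d$, with the following property.
For large $R$ and each $\la$ as in \eqref{line}, there is a set $Y_\la\subset Y$
of $m$ points for which the matrix $G:=(R_0(\la;p,q))_{p\in X,\,q\in Y_\la}$ is
invertible, with
\[
\norm{G^{-1}}\le R^Ce^{-\sigma}.
\]
\end{lemma}

We fix this $\ell$, so that $m\ge cR^{d-1}$. Choose
$\beta\in C_0^\infty(\{|x|<\frac12\})$ with
\begin{equation}\label{moments}
\int\beta=1,\qquad\int x^\alpha\beta(x)\,dx=0\quad\text{for }0<|\alpha|<2L .
\end{equation}
For $w\in\bbC^{X\cup Y}$ with $|w_p|\le e^{-3\sigma/4}$ for all $p$, define
\[
W_w(x):=\sum_{p\in X\cup Y}w_pR^{2d}\beta\bigl(R^2(x-p)\bigr).
\]
The terms have disjoint supports, so
\begin{equation}\label{Ck}
\norm{W_w}_{C^k}\le C_{k,L}R^{2(d+k)}e^{-3\sigma/4}.
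\end{equation}

\subsection{The determinant at logarithmic depth}

\begin{lemma}\label{det.lemma}
Let $L$ and then $R$ be large, and let $\la$ be as in \eqref{line}. Suppose that
$|w_p|=e^{-3\sigma/4}$ for $p\in X\cup Y_\la$ and that $w_p=0$ otherwise. Then
\[
\log|D_{W_w}(\la)|\ge m\sigma/4 .
\]
\end{lemma}

\begin{proof}
Write $W=W_w$, and let $\mathsf w$ be the diagonal $2m\times2m$ matrix of the
nonzero $w_p$. Let $\mathsf E(\la):L^2(S^{d-1})\to\bbC^{2m}$ have kernel
$e^{i\la p\cdot\omega}$, $p\in X\cup Y_\la$. We compare $A_W(\la)$ with
\[
A':=a_d\la^{d-2}\mathsf E(-\la)^t\,\mathsf w\,\mathsf E(\la).
\]
On $\supp W$ we have $|x|\le\frac12+\rho$, and so
$|e^{\pm i\la x\cdot\omega}|\le e^{(1/2+\rho)\sigma}$. In the definition of $A_W$, write
\[
(I+WR_0(-\la))^{-1}W=W-WR_0(-\la)(I+WR_0(-\la))^{-1}W .
\]
By \eqref{Ck}, the second term contributes an operator of trace norm at most
$R^Ce^{-3\sigma/2}e^{(1+2\rho)\sigma}$. The first term contributes
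$a_d\la^{d-2}\int W(x)\mathsf K(x)\,dx$, where $\mathsf K(x)$ is the rank one
operator with kernel $e^{i\la x\cdot(\omega'-\omega)}$. For $|x|\le\frac12+\rho$,
the derivatives of $\mathsf K$ of order $2L$ have trace norm at most
$C_LR^{2L}e^{(1+2\rho)\sigma}$. By Taylor's formula and \eqref{moments}, replacing
each bump by a point mass costs at most $R^{C-2L}e^{(1+2\rho)\sigma}$ in trace
norm. As $R^{-2L}=e^{-2\sigma}$, we obtain
\begin{equation}\label{error}
\norm{A_W(\la)-A'}_1\le R^Ce^{-(1/2-2\rho)\sigma}.
\end{equation}

Next let $T:=a_d\la^{d-2}\mathsf E(\la)\mathsf E(-\la)^t$. An entry of $T$ joining
two points of the same disk is at most $R^Ce^{2\rho\sigma}$ in modulus. By
\eqref{stone} and \eqref{kernel}, an entry joining $p\in X$ to $q\in Y_\la$ is
$R_0(\la;p,q)+O(R^C)$. Thus
\[
\mathsf w^{-1}+T=\begin{pmatrix}0&G\\G^T&0\end{pmatrix}+O(R^Ce^{3\sigma/4}).
\]
For large $L$, Lemma~\ref{matrix.lemma} gives
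$\norm{(\mathsf w^{-1}+T)^{-1}}\le R^Ce^{-\sigma}$. It follows that
\[
|\det(I+A')|=|\det\mathsf w|\,|\det(\mathsf w^{-1}+T)|
\ge(R^{-C}e^{\sigma/4})^{2m}\ge e^{m\sigma/3}.
\]
It also follows that
\[
(I+A')^{-1}=I-a_d\la^{d-2}\mathsf E(-\la)^t(\mathsf w^{-1}+T)^{-1}\mathsf E(\la)
\]
has norm at most $R^Ce^{2\rho\sigma}$. By \eqref{error}, the operator
$A'':=(I+A')^{-1}(A_W(\la)-A')$ has $\norm{A''}_1\le\frac12$ for large $L$. Hence
$|\det(I+A'')|\ge e^{-1}$. The lemma follows from
$D_W(\la)=\det(I+A')\det(I+A'')$.
\end{proof}

The set $Y_\la$ depends on $\la$. Averaging over the phases of $w$ gives a single
potential which works on the whole segment.

\begin{prop}\label{lower.prop}
There is $c_0>0$, depending only on $d$, with the following property. For each $k$
there is $L$ such that, for all large $R$, some complex $W\in C_0^\infty(\bbR^d)$
supported within distance $R^{-2}$ of $\Pi_+\cup\Pi_-$ satisfies
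$\norm W_{C^k}\le1$ and
\[
\nu_{W,R}\bigl([\tfrac52,\tfrac72]+i[-\delta,0]\bigr)\ge c_0,\qquad
\delta:=\frac{L\log R}{R}.
\]
\end{prop}

\begin{proof}
Take $L>3(d+k)$, large enough for Lemma~\ref{det.lemma}. Then
$\norm{W_w}_{C^k}\le1$ for large $R$, by \eqref{Ck}. For fixed $\la$, the function
$w\mapsto\log|D_{W_w}(\la)|$ is plurisubharmonic. Apply the sub-mean value
inequality in each variable $w_q$ with $q\in Y\setminus Y_\la$. By
Lemma~\ref{det.lemma}, the mean of this function over the torus
\[
\{w;\ |w_p|=e^{-3\sigma/4}\text{ for all }p\in X\cup Y\}
\]
is at least $m\sigma/4\ge c\delta R^d$. This torus does not depend on $\la$. Fix a
nonzero $\phi\in C_0^\infty((\frac52,\frac72);[0,1])$. By Fubini's theorem, there is
a point $w$ of the torus for which $W:=W_w$ satisfies
\begin{equation}\label{line.mean}
\int\phi(s)\,u_{W,R}(s-i\delta)\,ds\ge c\delta .
\end{equation}

Now test \eqref{riesz} against $\phi(\re z)(\im z+\delta)_+$, recalling that
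$u_{W,R}$ vanishes for $\im z\ge1/R$. The left side of \eqref{line.mean} equals
\[
\int\phi(\re z)(\im z+\delta)_+\,\Delta u_{W,R}
-\int\phi''(\re z)(\im z+\delta)_+\,u_{W,R}.
\]
In both integrals $(\im z+\delta)_+\le2\delta$. Dividing by $\delta$, we get
\[
c\le4\pi\,\nu_{W,R}\bigl([\tfrac52,\tfrac72]+i[-\delta,0]\bigr)+CR^{-1/2}
+C\int_{\Omega\cap\{|\im z|\le\delta\}}|u_{W,R}| .
\]
The last term tends to zero as $R\to\infty$, by the compactness statement of
Lemma~\ref{growth.lemma}.
\end{proof}

\section{Global construction}\label{global.sec}

\subsection{Determinant estimates}
Creating resonances near the real axis is not enough for Theorem~\ref{main}, since
as many might be lost elsewhere in the disk. The next lemma prevents this. It says
that a small real perturbation of $V$ can achieve, on average, the larger of the
determinants of $V$ and $W$.

\begin{lemma}\label{mix.lemma}
Fix a real potential $V$, a bounded measurable weight $\kappa\ge0$ on $\Omega$, and
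$\eps>0$. For all large $R$ and all complex $W$ with $\norm W_\infty\le1$, there are
$t_0,t_1,t_2\in[-\eps,\eps]$ such that
\begin{equation}\label{Vprime}
V':=(1+t_0)V+t_1\re W+t_2\im W
\end{equation}
satisfies
\[
\int_\Omega\kappa\,u_{V',R}\ge\int_\Omega\kappa\max(u_{V,R},u_{W,R})-\eps .
\]
\end{lemma}

\begin{proof}
Write $I(V):=\int_\Omega\kappa\,u_{V,R}$. By Lemma~\ref{growth.lemma},
$|I|\le C_\kappa$ on all potentials bounded by $R^{1/2}$. Let $C$ be the upper bound
for $u_{V,R}$ in that lemma, and fix $r>2$. For large $R$, the function
\[
v(z,s):=C-u_{V+s(W-V),R}(z)
\]
is nonnegative and superharmonic in $s$ near $\{|s|\le r\}$, or identically
$+\infty$. The lower bound for the Poisson kernel at $s=0$ and at $s=1$ gives
\[
\frac1{2\pi}\int_0^{2\pi}v(z,re^{i\alpha})\,d\alpha
\le\frac{r+1}{r-1}\min\bigl(v(z,0),v(z,1)\bigr).
\]
Integrate against $\kappa$ and use $\int_\Omega\kappa\,v(\cdot,0)\le C_\kappa$. We
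find an $s$ with $|s|=r$ and
\begin{equation}\label{circle}
I\bigl(V+s(W-V)\bigr)\ge\int_\Omega\kappa\max(u_{V,R},u_{W,R})-C_\kappa/r .
\end{equation}
We choose $r$ so that $C_\kappa/r\le\eps/2$.

Write $s(W-V)=W_1+iW_2$ with $W_1,W_2$ real. Each $W_j$ is a real combination of
$V$, $\re W$ and $\im W$, with coefficients at most $r$ in modulus. For large $R$,
the function
\[
\psi(t):=I(V-t^2W_1+tW_2)
\]
is subharmonic and bounded by $C_\kappa$ in modulus for $|t|\le R^{1/5}$. The left
side of \eqref{circle} is $\psi(i)$. Let $\eps':=\min(1,\eps/2r)$, and let
$\mathcal G$ be the Green function of $\bbC\setminus[0,\eps']$ with pole at
infinity. On $|t|=R^{1/5}$ we have $\mathcal G\ge\frac16\log R$ for large $R$. By the
maximum principle in the slit disk,
\[
\psi(i)\le\max_{[0,\eps']}\psi+\frac{12\,C_\kappa\,\mathcal G(i)}{\log R}.
\]
For large $R$ the last term is at most $\eps/2$. We take $V'=V-t^2W_1+tW_2$, where
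$t\in[0,\eps']$ attains the maximum.
\end{proof}

To compare the determinants of \S\ref{an.sec} and \S\ref{arr.sec}, we use the
harmonic function
\[
H(z):=1+2\theta^{-1}\im z-\re\bigl((z-3)^2\bigr).
\]
It is negative near the line $\im z=-\theta$. Let $\chi\in C^\infty(\bbR;[0,1])$
equal $1$ on $(-\infty,\theta/2]$ and $0$ on $[\theta,\infty)$. Put
$\Psi(z):=\chi(\im z)\max(H(z),0)^3$ for $\im z\ge-\theta$, and $\Psi:=0$ below
that line. Then $\Psi\in C_0^2(\Omega)$, and $\Psi$ is subharmonic for
$\im z<\theta/2$. In the closed lower half-plane $\Psi\le\mathbf 1_\Sigma$, while
$\Psi\ge(3/4)^3>\frac13$ on $[\frac52,\frac72]$. Define the weight
\[
\kappa_0:=\mathbf 1_{\{\im z<\theta/2\}}\,\Delta\Psi\ge0 .
\]
By \eqref{riesz}, for large $R$,
\begin{equation}\label{test}
\int_\Omega\kappa_0\,u_{V,R}=2\pi\int\Psi\,d\nu_{V,R}+O_\eta(R^{-1/2})
\le2\pi\,\nu_{V,R}(\Sigma)+O_\eta(R^{-1/2}).
\end{equation}
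The equality in \eqref{test} shows that, for large $R$, the potentials $W$ of
Proposition~\ref{lower.prop} satisfy
\begin{equation}\label{testW}
\int_\Omega\kappa_0\,u_{W,R}\ge2\pi c_0/3 .
\end{equation}

From now on $\eta$ is so small that the bound in Proposition~\ref{upper.prop} is at
most $c_0/8$. We set $\gamma_0:=c_0/\norm{\kappa_0}_\infty$.

\begin{prop}\label{jump.prop}
Let $V\in\cX_0$ and let $\mathcal U$ be a neighbourhood of $V$ in $\cX$. For all
large $R$ there are $V',V''\in\mathcal U$, bounded by $\norm V_\infty+1$, such that
\[
J_R(V')\ge J_R(V)+\tfrac45\gamma_0,\qquad
\int_\Omega\kappa_0\,u_{V'',R}>\tfrac12\pi c_0 .
\]
\end{prop}

\begin{proof}
Choose $k$ so that $\mathcal U$ contains a $C^k$ neighbourhood of $V$ in $\cX$, and
let $W$ be given by Proposition~\ref{lower.prop}. For $\eps$ small and $R$ large,
every potential of the form \eqref{Vprime} lies in $\mathcal U$ and is bounded by
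$\norm V_\infty+1$. When $\cX$ is the nonnegative cone, this uses the positivity of
$V$ on $\Pi_\pm$.

By Proposition~\ref{upper.prop}, \eqref{test} and \eqref{testW},
\[
\int_\Omega\kappa_0\,(u_{W,R}-u_{V,R})\ge2\pi c_0\bigl(\tfrac13-\tfrac18\bigr)-o(1)\ge c_0
\]
for large $R$. Hence
\[
\int_\Omega\max(u_{V,R},u_{W,R})=J_R(V)+\int_\Omega(u_{W,R}-u_{V,R})_+
\ge J_R(V)+\gamma_0 .
\]
Lemma~\ref{mix.lemma} with $\kappa=1$ and $\eps$ small now gives $V'$. The same
lemma with $\kappa=\kappa_0$, together with \eqref{testW}, gives $V''$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
For large integers $n$, let
\[
\mathcal F_n:=\bigl\{V\in\cX;\ \norm V_\infty\le n,\
|J_R(V)-J_{R'}(V)|\le\tfrac15\gamma_0\text{ for all }R,R'\ge n^2\bigr\}.
\]
This set is closed, because each $J_R$ is continuous. Suppose that it contains a
nonempty open set $\mathcal U$. After shrinking $\mathcal U$, we may assume that
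$J_{n^2}$ varies by at most $\frac15\gamma_0$ on $\mathcal U$. Then
\[
|J_R(V')-J_R(V)|\le\tfrac35\gamma_0\qquad\text{for all }V,V'\in\mathcal U,\ R\ge n^2 .
\]
By Lemma~\ref{dense.lemma}, $\mathcal U$ contains an element $V$ of $\cX_0$. This
contradicts Proposition~\ref{jump.prop}.

So each $\mathcal F_n$ is nowhere dense, and by Baire's theorem the complement of
their union is a dense $G_\delta$. For $V$ in this complement,
\[
\limsup_{R\to\infty}J_R(V)-\liminf_{R\to\infty}J_R(V)\ge\tfrac15\gamma_0 .
\]
Lemma~\ref{jensen.lemma} gives the theorem, with $\gamma=\gamma_0/(5c_d)$. \qed

\subsection{Counting resonances near the real axis}
Let $N_V(R,\theta)$ be the number of resonances in $[2R,4R]+i[-\theta R,0]$. For real
$V$ and large $R$ it equals $R^d\nu_{V,R}(\Sigma)$.

\begin{prop}\label{sector.prop}
There are $C,c>0$, depending only on $d$, such that for all small $\eta$ and all $V$
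in a dense $G_\delta$ subset of $\cX$,
\[
\liminf_{R\to\infty}\frac{N_V(R,\theta)}{R^d}\le C\eta^{1/5},\qquad
\limsup_{R\to\infty}\frac{N_V(R,\theta)}{R^d}\ge c .
\]
\end{prop}

\begin{proof}
Let $C$ be twice the constant of Proposition~\ref{upper.prop}, and let $n$ be large.
Consider the set of $V$ with $\nu_{V,R}(\Sigma)<C\eta^{1/5}$ for some
$R>\max(n,\norm V_\infty^2)$. It is open by Hurwitz's theorem, and it is dense
because it contains $\cX_0$. Consider also the set of $V$ with
$\int_\Omega\kappa_0\,u_{V,R}>\frac12\pi c_0$ for some $R>\max(n,\norm V_\infty^2)$.
It is open by continuity, and it is dense by Proposition~\ref{jump.prop}. On the
intersection of all these sets the first inequality holds, and \eqref{test} gives the
second with $c=c_0/4$.
\end{proof}

\appendix
\section{Inverting the interaction matrix}

\begin{proof}[Proof of Lemma~\ref{matrix.lemma}]
We first construct a right inverse of the rectangular matrix
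$\widetilde G:=(R_0(\la;p,q))_{p\in X,\,q\in Y}$. Fix
$\phi\in C_0^\infty(\{|q'|<\rho\})$ with $\int\phi=1$, and define a $Y\times X$ matrix by
\[
M_{qp}:=R^{-2(d-1)}\,\frac{\phi(q')}{R_0(\la;p,q)} .
\]
Since $|p-q|\ge1$, formula \eqref{kernel} gives $\norm M\le R^Ce^{-\sigma}$.

For $p,\tilde p\in X$, the entry $(\widetilde GM)_{p\tilde p}$ is the Riemann sum with
mesh $R^{-2}$ of the function
\[
f_{p\tilde p}(q'):=\phi(q')\frac{R_0(\la;p,q)}{R_0(\la;\tilde p,q)}
=e^{i\la(|p-q|-|\tilde p-q|)}\,b_{p\tilde p}(q'),\qquad q=(q',\tfrac12).
\]
By \eqref{kernel}, each derivative of $b_{p\tilde p}$ is bounded uniformly in
$p,\tilde p,\la$ and $L$. Hence $\norm{f_{p\tilde p}}_{C^N}\le C_NR^Ne^\sigma$. By
Poisson summation, for each $N\ge d$,
\begin{equation}\label{riemann}
\Bigl|(\widetilde GM)_{p\tilde p}-\int f_{p\tilde p}\Bigr|\le C_NR^{-N}e^\sigma .
\end{equation}

If $p=\tilde p$, the integral is $1$. Otherwise put $r:=|p-\tilde p|$ and
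$\varphi(q'):=(|p-q|-|\tilde p-q|)/r$. Then $|\varphi|\le1$, and each derivative of
$\varphi$ is bounded uniformly in $p,\tilde p$. We have
$\nabla_{q'}|p-q|=v/\sqrt{1+|v|^2}$ with $v=q'-p'$, and this is a bi-Lipschitz function
of $v$ for $|v|\le2\rho$. So $|\nabla\varphi|\ge c$, and integration by parts gives
\begin{equation}\label{nonstat}
\Bigl|\int f_{p\tilde p}\Bigr|\le C_N(Rr)^{-N}e^{\sigma r}.
\end{equation}
For $r\le1/\sigma$ we use \eqref{nonstat} with $N=d$. The sum of these terms over a
row or a column is at most
\[
C\ell^{-d}\sum_{j\in\bbZ^{d-1}\setminus\{0\}}|j|^{-d}.
\]
We fix $\ell$, depending only on $d$, so that this is at most $\frac14$. For
$r>1/\sigma$, and in \eqref{riemann}, we take $N$ large depending on $L$. The row and
column sums of those terms then tend to zero as $R\to\infty$. By Schur's test,
$\norm{\widetilde GM-I}\le\frac12$ for large $R$.

In particular $\widetilde G$ has rank $m$. Choose the set $Y_\la$ of $m$ columns so
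that the corresponding square submatrix $G$ has the largest possible $|\det G|$. By
Cramer's rule, all entries of $G^{-1}\widetilde G$ have modulus at most $1$, so
$\norm{G^{-1}\widetilde G}\le R^C$. Finally,
\[
G^{-1}=(G^{-1}\widetilde G)\,M\,(\widetilde GM)^{-1}
\]
has norm at most $R^Ce^{-\sigma}$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BG} D.~Borthwick and C.~Guillarmou, \emph{Upper bounds for the number of
resonances on geometrically finite hyperbolic manifolds}, J. Eur. Math. Soc.
\textbf{18} (2016), 997--1041.

\bibitem{Ch1} T.~Christiansen, \emph{Several complex variables and the distribution of
resonances in potential scattering}, Comm. Math. Phys. \textbf{259} (2005), 711--728.

\bibitem{Ch2} T.~Christiansen, \emph{Schr\"odinger operators with complex-valued
potentials and no resonances}, Duke Math. J. \textbf{133} (2006), 313--323.

\bibitem{Ch3} T.~Christiansen, \emph{Schr\"odinger operators and the distribution of
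resonances in sectors}, Anal. PDE \textbf{5} (2012), 961--982.

\bibitem{CH} T.~Christiansen and P.~D. Hislop, \emph{The resonance counting function for
Schr\"odinger operators with generic potentials}, Math. Res. Lett. \textbf{12} (2005),
821--826.

\bibitem{CV} C.~Cuevas and G.~Vodev, \emph{Sharp bounds on the number of resonances for
conformally compact manifolds with constant negative curvature near infinity}, Comm.
Partial Differential Equations \textbf{28} (2003), 1685--1704.

\bibitem{Cu} T.~Cunningham, \emph{Schr\"odinger operators with generic potentials achieve
maximal resonance density}, preprint (2026), arXiv:2606.09358.

\bibitem{DS} M.~Dimassi and J.~Sj\"ostrand, \emph{Spectral asymptotics in the
semi-classical limit}, London Math. Soc. Lecture Note Ser. 268, Cambridge Univ. Press,
1999.

\bibitem{DV} T.-C. Dinh and D.-V. Vu, \emph{Asymptotic number of scattering resonances for
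generic Schr\"odinger operators}, Comm. Math. Phys. \textbf{326} (2014), 185--208.

\bibitem{DZ} S.~Dyatlov and M.~Zworski, \emph{Mathematical theory of scattering
resonances}, Grad. Stud. Math. 200, Amer. Math. Soc., 2019.

\bibitem{Fr} R.~Froese, \emph{Asymptotic distribution of resonances in one dimension},
J. Differential Equations \textbf{137} (1997), 251--272.

\bibitem{GZ} L.~Guillop\'e and M.~Zworski, \emph{Polynomial bounds on the number of
resonances for some complete spaces of constant negative curvature near infinity},
Asymptotic Anal. \textbf{11} (1995), 1--22.

\bibitem{HaS} M.~Hager and J.~Sj\"ostrand, \emph{Eigenvalue asymptotics for randomly
perturbed non-selfadjoint operators}, Math. Ann. \textbf{342} (2008), 177--243.

\bibitem{Ho} L.~H\"ormander, \emph{The analysis of linear partial differential
operators~I}, Springer, 1983.

\bibitem{HoS} L.~H\"ormander and R.~Sigurdsson, \emph{Growth properties of
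plurisubharmonic functions related to Fourier--Laplace transforms}, J. Geom. Anal.
\textbf{8} (1998), 251--311.

\bibitem{Hu} W.~Hunziker, \emph{Distortion analyticity and molecular resonance curves},
Ann. Inst. H. Poincar\'e Phys. Th\'eor. \textbf{45} (1986), 339--358.

\bibitem{Sj} J.~Sj\"ostrand, \emph{Weyl law for semi-classical resonances with randomly
perturbed potentials}, M\'em. Soc. Math. Fr. \textbf{136} (2014).

\bibitem{SZ} J.~Sj\"ostrand and M.~Zworski, \emph{Distribution of scattering poles near
the real axis}, Comm. Partial Differential Equations \textbf{17} (1992), 1021--1035.

\bibitem{St} P.~Stefanov, \emph{Sharp upper bounds on the number of the scattering
poles}, J. Funct. Anal. \textbf{231} (2006), 111--142.

\bibitem{Z1} M.~Zworski, \emph{Distribution of poles for scattering on the real line},
J. Funct. Anal. \textbf{73} (1987), 277--296.

\bibitem{Z2} M.~Zworski, \emph{Sharp polynomial bounds on the number of scattering poles
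of radial potentials}, J. Funct. Anal. \textbf{82} (1989), 370--403.

\bibitem{Z3} M.~Zworski, \emph{Sharp polynomial bounds on the number of scattering
poles}, Duke Math. J. \textbf{59} (1989), 311--323.

\bibitem{Z4} M.~Zworski, \emph{Mathematical study of scattering resonances}, Bull. Math.
Sci. \textbf{7} (2017), 1--85.

\end{thebibliography}

\end{document}
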